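\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ker}{\operatorname{Ker}}

\begin{document}

\title{Self intersections of paths in lens spaces\\
and the homotopy types of configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach to a lens space an operation that records how paths along its core circles run over each other, and identify it with a cup product on a covering of the two-point configuration space. It follows that three-dimensional lens spaces with homotopy equivalent configuration spaces are homeomorphic, and that configuration spaces of closed manifolds fail to be homotopy invariant in every odd dimension greater than one.
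\end{abstract}

\section{Introduction}

A homeomorphism keeps distinct points distinct, and a homotopy equivalence need not. One may therefore expect the space $F_n(M)$ of ordered $n$-tuples of distinct points of a closed manifold $M$ to remember more than the homotopy type of $M$. Longoni and Salvatore \cite{LS} confirmed this for the homotopy equivalent lens spaces $L(7,1)$ and $L(7,2)$. Their example raises the following problem: {\it if $L$ and $L'$ are three-dimensional lens spaces and $F_2(L)\simeq F_2(L')$, must $L$ and $L'$ be homeomorphic?}

In this paper we answer the question affirmatively. Let $L$ be a lens space of any odd dimension at least three, with fundamental group $G=\Z/p$. Let $\F$ be a prime field whose characteristic divides $p$, and $V\subset\F[G]$ the augmentation ideal. In \S\ref{sec:op} we define a bilinear map
$$\mu_L\colon V\times V\to V.$$
A loop that winds around a core circle of $L$ runs over itself, and its lifts to the universal covering overlap along arcs. The map $\mu_L$ collects the end points of such overlaps.

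The method resembles that of Kawazumi and Kuno \cite{KK}, who refined Turaev's self intersection of a path on a surface \cite{Tu}. Their operation vanishes on simple paths and is preserved by diffeomorphisms. They use these two facts to show that certain algebraic automorphisms are not geometric. Our argument has a similar outline, although no theorem of \cite{KK} is needed in the proofs. In \S\ref{sec:inv} we show that $\mu_L$ is a cup product on a $p$-fold covering of $F_2(L)$ (Proposition \ref{cup}), so that a homotopy equivalence of configuration spaces preserves it up to an explicit ambiguity. The small spheres linking the lifts of the diagonal have vanishing self intersection in a suitable sense. In the cases we need, this property characterizes them (Proposition \ref{simple}).

Longoni and Salvatore used Massey products on the universal covering of $F_2(L)$, computed by intersecting families of paths. Miller \cite{Mi} computed these products for all three-dimensional lens spaces. Evans-Lee and Saveliev \cite{ES} studied the problem above by means of Massey products and differential characters, and obtained partial results. Our cup product is a relative of the string coproduct. Naef \cite{Na} found that this coproduct distinguishes $L(7,1)$ from $L(7,2)$, and Naef, Rivera and Wahl \cite{NRW} extended his computation to all three-dimensional lens spaces. Naef and Safronov \cite{NS} related it to Whitehead torsion. The string coproduct depends on $F_2(L)$ together with its boundary and its map to $L\times L$. An abstract homotopy equivalence need not respect these data, and a priori it may act on $V$ by an arbitrary unit. The characterization of the linking spheres removes this difficulty.

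In \S\ref{sec:three} and \S\ref{sec:high} we draw two consequences. The first is the solution of the problem, for all $p$, all $n\ge2$, and both ordered and unordered configurations (Theorem \ref{main3}). The second is the same statement in each higher odd dimension, for all but finitely many primes $p$ (Theorem \ref{mainhigh}). This gives homotopy equivalent closed manifolds with inequivalent configuration spaces in every odd dimension at least three (Corollary \ref{examples}). We know of no earlier such examples in dimension greater than three. We do not treat even-dimensional or simply connected manifolds. For positive results on homotopy invariance, see \cite{Le} \cite{AK} \cite{CW} \cite{Id}.

\tableofcontents

\section{The intersection product of a lens space}
\label{sec:op}

Let $p,k\ge2$, $G=\Z/p$ and $\zeta=e^{2\pi\sqrt{-1}/p}$. We write $\langle g\rangle\in\{0,\dots,p-1\}$ for the representative of $g\in G$. Given units $q_1,\dots,q_k\in G$, the group $G$ acts freely on the unit sphere $S\subset\C^k$ by
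$$g\cdot(z_1,\dots,z_k)=(\zeta^{q_1g}z_1,\dots,\zeta^{q_kg}z_k).$$
The quotient is the lens space $L=L(p;q_1,\dots,q_k)$, of dimension $2k-1$.

For $L'=L(p;q'_1,\dots,q'_k)$, we write $L\sim L'$ if there is a unit $\alpha$ such that, after reordering, $q'_i=\pm\alpha q_i$ for all $i$. In this case $L$ and $L'$ are isometric, by a map that permutes the coordinates and conjugates some of them. We call $L$ {\it homogeneous} if $L\sim L(p;1,\dots,1)$. For $p\le4$ every lens space is homogeneous, so we assume $p\ge5$ in all the proofs.

We fix a prime $\ell$ dividing $p$ and put $\F=\Z/\ell$. Set
$$V_{\Z}=\Bigl\{a=\sum_{g\in G}a_g[g]\in\Z[G]\ ;\ \sum_g a_g=0\Bigr\},\qquad V=V_{\Z}\otimes\F.$$
A function $\varphi$ on $G$ is evaluated on $a$ by $\varphi(a)=\sum a_g\varphi(g)$. Thus $V^*$ is the space of functions $G\to\F$ modulo constants. We denote by $\delta_g$ the characteristic function of $\{g\}$.

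\subsection{Paths on a marked circle}
\label{circle}

Let $q\in G$ be a unit. Mark the point $\zeta^{qg}$ of the unit circle by $g$, and write $g>_qh$ if $\langle qg\rangle>\langle qh\rangle$. Let $\gamma_h$ be the counterclockwise arc from $h$ to the next marked point. For $a\in V_{\Z}$ set
$$P_q(a)=\sum_hA(h)\gamma_h,\qquad A(h)=\sum_{g>_qh}a_g.$$
This is a $1$-chain with boundary $a$. If $P_q(b)=\sum_hB(h)\gamma_h$, we define
\begin{equation}\label{defmu}
\mu_q(a,b)=\partial\Bigl(\sum_hA(h)B(h)\gamma_h\Bigr)\in V_{\Z}.
\end{equation}
In other words, $\mu_q(a,b)$ is the boundary of the overlap of the two chains. Its reduction modulo $\ell$ is denoted by the same symbol.

\begin{lem}
For $a,b\in V$ and any function $\varphi\colon G\to\F$, we have
\begin{equation}\label{mudual}
\varphi(\mu_q(a,b))=\sum_{g>_qh}a_gb_h\,(\varphi(h)-\varphi(g)).
\end{equation}
\end{lem}

\begin{proof}
The arc ending at $h$ has multiplicity $A(h)+a_h$ in $P_q(a)$. Hence the coefficient of $[h]$ in (\ref{defmu}) is
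$$(A(h)+a_h)(B(h)+b_h)-A(h)B(h)=b_h\sum_{g>_qh}a_g-a_h\sum_{h>_qg}b_g.$$
Multiply by $\varphi(h)$ and sum over $h$.
\end{proof}

We call $(a,b)\in V\times V$ a {\it disjoint pair} if the supports of $a$ and $b$ are disjoint. For such a pair, set
$$\omega_q(a,b)=\sum_{g>_qh}a_gb_h\in\F.$$
This is the intersection number of two $1$-chains in the unit disk with boundaries $a$ and $b$. We always regard $\omega_q$ as a function on the set of disjoint pairs.

\begin{lem}\label{omega}
\begin{enumerate}
\item The function $\omega_q$ is skew-symmetric and invariant under translations of $G$. Moreover $\omega_{-q}=-\omega_q$, and the pull-back of $\omega_q$ under the map $g\mapsto\alpha g$, for a unit $\alpha$, is $\omega_{\alpha q}$.
\item Let $d\ne0$. For $x\ne0,d$, set $\psi_{q,d}(x)=1$ if $\langle qx\rangle<\langle qd\rangle$, and $\psi_{q,d}(x)=0$ otherwise. Then for $x,y\ne0,d$ we have
$$\omega_q([d]-[0],[y]-[x])=\psi_{q,d}(y)-\psi_{q,d}(x).$$
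\end{enumerate}
\end{lem}

\begin{proof}
We have $\omega_q(a,b)+\omega_q(b,a)=(\sum a_g)(\sum b_h)=0$. Also $\omega_q(a,b)=\sum_hb_hA(h)$. If $b_h\neq0$, then $a_h=0$, so $A(h)$ is the multiplicity of $P_q(a)$ on both sides of the point $h$. Since $\sum b_h=0$, we may replace $P_q(a)$ by any chain on the circle with boundary $a$. Hence $\omega_q$ is unchanged by a rotation of the circle, and changes sign under a reflection. The remaining assertions follow directly from the definition.
\end{proof}

For an integer $u$ prime to $p$ with $1\le u<p/2$, we write $\chi_u=\psi_{u,1}$. Explicitly,
\begin{equation}\label{chi}
\chi_u(x)=\Bigl\lfloor\frac{ux}{p}\Bigr\rfloor-\Bigl\lfloor\frac{u(x-1)}{p}\Bigr\rfloor,\qquad 2\le x\le p-1.
\end{equation}
Note that $\chi_1=0$, and that $\chi_u(2)=0$ for all such $u$. We shall use the following condition on $p$ and $\ell$.

\medskip
\noindent$(\mathrm{I}_s)$\quad {\it Any collection of at most $s$ of the functions $\chi_u$, with distinct indices $2\le u<p/2$, is linearly independent over $\F$.}

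\begin{lem}\label{indep}
Assume $(\mathrm{I}_s)$. Then any collection of at most $s+1$ of the functions $\omega_q$, with indices distinct up to sign, is linearly independent over $\F$.
\end{lem}

\begin{proof}
By Lemma \ref{omega} (1) we may assume that one index is $1$ and that the others lie between $2$ and $p/2$. Suppose $\sum w_u\omega_u=0$. By Lemma \ref{omega} (2) the function $\sum w_u\chi_u$ is constant, and it vanishes at $2$. Hence $w_u=0$ for $u\ne1$. Finally $\omega_1([2]-[0],[1]-[3])=1$, so $w_1=0$.
\end{proof}

\subsection{Simple classes}

For $L=L(p;q_1,\dots,q_k)$ we define
$$\mu_L=\sum_{i=1}^kq_i^{-1}\mu_{q_i}\colon V\times V\to V,\qquad\omega_L=\sum_{i=1}^kq_i^{-1}\omega_{q_i}.$$
The function $\omega_L$ can be read off from $\mu_L$. Indeed, let $(a,b)$ be a disjoint pair and $\varphi$ the characteristic function of the support of $b$. Then (\ref{mudual}) gives
\begin{equation}\label{recover}
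\varphi(a)=\varphi(b)=0,\qquad\varphi(\mu_L(a,b))=\omega_L(a,b).
\end{equation}

For $U\subset G$, let $V_U\subset V$ be the subspace of elements supported in $U$, and let $U^c=G\setminus U$.

\begin{dfn}
A non-zero class $\varphi\in V^*$ is {\it simple} for $L$ if $\varphi(\mu_L(a,b))=0$ for all $a,b\in\Ker\varphi$. A subset $U\subset G$ is a {\it split} of $L$ if $\omega_L(V_U,V_{U^c})=0$. A split is {\it proper} if $2\le|U|\le p-2$.
\end{dfn}

The tensor $\varphi\circ\mu_L\in V^*\otimes V^*$ plays the role of the self intersection of $\varphi$. Simplicity means that it vanishes modulo terms having $\varphi$ as a factor.

\begin{prop}\label{simple}
The classes $\delta_g$ are simple. If $L$ has no proper split, every simple class is a scalar multiple of some $\delta_g$.
\end{prop}

\begin{proof}
The first assertion is clear from (\ref{mudual}). For the second, let $K(g,h)$ be the sum of the $q_i^{-1}$ over those $i$ with $g>_{q_i}h$. Then
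\begin{equation}\label{K}
\varphi(\mu_L(a,b))=\sum_{g,h}a_gb_hK(g,h)(\varphi(h)-\varphi(g)),
\end{equation}
and $\omega_L(a,b)=\sum a_gb_hK(g,h)$ for a disjoint pair.

Let $\varphi$ be a non-constant function representing a simple class. We claim that every non-empty level set $U$ of $\varphi$ is a split. We may assume $U=\varphi^{-1}(0)$. Take $a\in V_U$ and $b'\in V_{U^c}$. Put $b_h=b'_h/\varphi(h)$ for $h\notin U$, and choose the coefficients on $U$ so that $b\in V$. Then $\varphi(a)=0$ and $\varphi(b)=\sum b'_h=0$. By (\ref{K}) we obtain $\omega_L(a,b')=\varphi(\mu_L(a,b))=0$, as claimed.

Suppose there is no proper split. If some level set has at least two elements, it has $p-1$ elements, and $\varphi$ is a multiple of some $\delta_g$ modulo constants. It remains to exclude the case where $\varphi$ is injective.

In that case $\ell$ is odd. Put $w=\sum q_i^{-1}$. Since $K(g,h)+K(h,g)=w$ for $g\ne h$, the matrix
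$$N(g,h)=\Bigl(K(g,h)-\frac w2\Bigr)(\varphi(h)-\varphi(g))$$
is symmetric, with zero diagonal. On $V$ it defines the bilinear form (\ref{K}). So it vanishes on the common kernel in $\F[G]$ of the functions $1$ and $\varphi$. Hence there are functions $e$ and $c$ on $G$ with
$$N(g,h)=e(g)+e(h)+c(g)\varphi(h)+\varphi(g)c(h).$$
Setting $g=h$ gives $e=-c\varphi$, so $N(g,h)=(c(g)-c(h))(\varphi(h)-\varphi(g))$. Therefore $K(g,h)=w/2+c(g)-c(h)$ for all $g\ne h$, and $\omega_L=0$. Then every subset of $G$ is a split, which is a contradiction.
\end{proof}

\subsection{Minimal splits}

The uncrossing argument below is standard in the theory of split decompositions of graphs; see Cunningham \cite{Cu}.

\begin{lem}\label{minimal}
If $L$ has a proper split, then it has a split $U$ of one of the following forms:
\begin{enumerate}
\item $U=\{0,d\}$, where $1\le d\le p/2$;
\item $U=dG$, where $d$ divides $p$ and $2\le d\le p/2$.
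\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{omega} (1), complements and translates of splits are splits. If $U$ and $W$ are splits and $U\cup W\ne G$, then $U\cap W$ is a split. Indeed $U^c$ meets $W^c$, so that $V_{(U\cap W)^c}=V_{U^c}+V_{W^c}$.

Let $U$ be a proper split of least cardinality. Then $|U|\le p/2$, and we may assume $0\in U$. Suppose that some translate $W\ne U$ meets $U$. Neither $U\cup W$ nor $U\cup W^c$ is all of $G$. So $U\cap W$ and $U\cap W^c$ are non-empty splits smaller than $U$, and each has exactly one element. Thus $|U|=2$, and a translate of $U$ has the first form. If there is no such $W$, then $U+g=U$ for every $g\in U$. Hence $U$ is a subgroup, and it has the second form.
\end{proof}

\section{Homotopy invariance of the intersection product}
\label{sec:inv}

In this section we recover $\mu_L$ from the configuration spaces of $L$. Cohomology has integer coefficients unless others are indicated.

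\subsection{Two coverings of $F_2(L)$}
\label{coverings}

Set
$$X=\{(x,y)\in S\times S\ ;\ y\notin Gx\}.$$
The first projection $X\to S$ is a fiber bundle. Its fiber $S\setminus Gx$ is homotopy equivalent to a wedge of $p-1$ spheres of dimension $2k-2$. So $X$ is simply connected, and it is the universal covering of $F_2(L)=X/(G\times G)$.

By Alexander duality we identify $H^{2k-2}(S\setminus Gx)$ with $V_{\Z}$, in such a way that the class dual to an arc from $gx$ to $hx$ is $[h]-[g]$. This identification depends only on the orientation of $S$, and is locally constant in $x$. Up to a common sign, $\delta_g$ is evaluation on a small sphere around $gx$.

Let $Y$ be the quotient of $X$ by the diagonal subgroup of $G\times G$. It is a $p$-fold covering of $F_2(L)$, with $\pi_1(Y)=G$, and it fibers over $L$ with fiber $S\setminus Gx$. Let $t$ be the first Chern class of the flat line bundle on $L$, or on $Y$, given by the character $g\mapsto\zeta^g$. Recall that $t^{k-1}$ is a basis of $H^{2k-2}(L;\F)$, and that $t^k=0$.

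\subsection{A product formula}

\begin{prop}\label{cup}
There is a linear map $V_{\Z}\to H^{2k-2}(Y)$, $a\mapsto\bar a$, such that $\bar a$ restricts to $a$ on every fiber, and
\begin{equation}\label{product}
\bar a\,\bar b=q_1\cdots q_k\;t^{k-1}\,\overline{\mu_L(a,b)}\quad\text{in }H^{4k-4}(Y;\F).
\end{equation}
\end{prop}

\begin{proof}
The torus $T=(S^1)^k$ acts on $S$ coordinatewise, and on $X$ diagonally. By the Gysin sequence,
$$R:=H_T^*(S)=\Z[t_1,\dots,t_k]/(t_1\cdots t_k),$$
where $t_i$ is the Euler class of the $i$-th coordinate line. The Borel construction $S_T$ is simply connected, and the Serre spectral sequence of $X_T\to S_T$ is concentrated in even degrees. Hence there is a linear map $V_{\Z}\to H_T^{2k-2}(X)$, $a\mapsto\hat a$, such that $\hat a$ restricts to $a$ on the fibers. We obtain an isomorphism
$$H_T^*(X)/R\cong R\otimes V_{\Z},\qquad r\hat a\mapsto r\otimes a,$$
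which does not depend on the choice of the lifts $\hat a$. Let $m(a,b)\in R^{2k-2}\otimes V_{\Z}$ be the image of $\hat a\hat b$.

We compute $m(a,b)$ over the core circles. Let $C_i\subset S$ be the unit circle of the $i$-th coordinate line, $x_i\in C_i$ the $i$-th basis vector, and $T_i\subset T$ its stabilizer. Then
$$R_i:=H_T^*(C_i)=R/(t_i),\qquad H_T^*(X|_{C_i})=H_{T_i}^*(S\setminus Gx_i).$$
The orbit $Gx_i$ marks $C_i$ as in \S\ref{circle}, with $q=q_i$. Each open arc $\gamma_h$ is a closed submanifold of $S\setminus Gx_i$, fixed pointwise by $T_i$. Its normal representation is the sum of the other coordinate lines, with the complex orientation, and has Euler class $e_i=\prod_{j\ne i}t_j$. So the equivariant classes dual to the arcs satisfy
$$[\gamma_h]^2=e_i[\gamma_h],\qquad[\gamma_g][\gamma_h]=0\quad(g\ne h).$$
The class $[P_{q_i}(a)]$ restricts to $a$ in ordinary cohomology. Hence the restriction of $\hat a$ equals $[P_{q_i}(a)]+\rho_i(a)$ for a linear map $\rho_i\colon V_{\Z}\to R_i^{2k-2}$. From (\ref{defmu}) we conclude that
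\begin{equation}\label{restrict}
m(a,b)|_{t_i=0}=e_i\otimes\mu_{q_i}(a,b)+\rho_i(a)\otimes b+\rho_i(b)\otimes a.
\end{equation}

The monomials $M$ of degree $k-1$ in $t_1,\dots,t_k$ form a basis of $R^{2k-2}$. Each of them omits some variable; choose one, $t_{i(M)}$. Necessarily $i(e_i)=i$. Define $\rho(a)\in R^{2k-2}$ by giving $M$ the coefficient that it has in $\rho_{i(M)}(a)$. Reading off the coefficient of $M$ from (\ref{restrict}) with $i=i(M)$, we find
$$m(a,b)=\sum_ie_i\otimes\mu_{q_i}(a,b)+\rho(a)\otimes b+\rho(b)\otimes a.$$
Replace $\hat a$ by $\hat a-\rho(a)$. This removes the last two terms, so that
$$\hat a\hat b\equiv\sum_ie_i\,\widehat{\mu_{q_i}(a,b)}\pmod{R^{4k-4}}.$$

Now restrict from $T$ to its subgroup $G$, which acts freely. Let $\bar a\in H_G^*(X)=H^*(Y)$ be the image of $\hat a$. The class $t_i$ is sent to $q_it$, and $e_i$ to $q_1\cdots q_k\,q_i^{-1}t^{k-1}$. The group $R^{4k-4}$ is sent into $H^{4k-4}(L)=0$. This proves (\ref{product}).
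\end{proof}

The Leray--Hirsch theorem now applies to $Y\to L$ and to $X\to S$. It gives the following facts.
\begin{enumerate}
\item[(a)] Every element of $H^{2k-2}(Y;\F)$ is uniquely of the form $\bar a+c\,t^{k-1}$ with $a\in V$ and $c\in\F$.
\item[(b)] The map $V\to H^{4k-4}(Y;\F)$, $a\mapsto t^{k-1}\bar a$, is injective.
\item[(c)] Restriction to a fiber identifies $H^{2k-2}(X)$ with $V_{\Z}$, and $H^{2k-2}(X;\F)$ with $V$. The pull-back of $\bar a+c\,t^{k-1}$ to $X$ is $a$.
\end{enumerate}
The diagonal subgroup of $G\times G$ lies in the connected group $T$, so it acts trivially on $H^{2k-2}(X)$. The quotient group $G$ acts on $V_{\Z}$ by translations, and this action is faithful.

\subsection{The case of $n$ points}

Let $B_n(L)=F_n(L)/\mathfrak S_n$ be the unordered configuration space. From now on $L'$ is a second lens space of dimension $2k-1$, and primes denote the objects attached to it. We consider the hypothesis

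\medskip
\noindent$(\mathrm H)$\quad {\it for some $n\ge2$, we have $F_n(L)\simeq F_n(L')$ or $B_n(L)\simeq B_n(L')$.}

\medskip
\noindent Since $\dim L\ge3$, we have $\pi_1(F_n(L))=G^n$ and $\pi_1(B_n(L))=G^n\rtimes\mathfrak S_n$. In particular, $(\mathrm H)$ implies $p=p'$.

\begin{lem}\label{reduce}
Assume $(\mathrm H)$. Then there is a map $f\colon F_2(L)\to F_2(L')$ with the following properties.
\begin{enumerate}
\item The homomorphism $f_*\colon G\times G\to G\times G$ maps the diagonal isomorphically onto the diagonal.
\item A lift $\tilde f\colon X\to X'$ induces an isomorphism on $H^{2k-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Every abelian normal subgroup of $G^n\rtimes\mathfrak S_n$ lies in $G^n$. Indeed, suppose that it contains an element with permutation $\sigma$. Then it contains $(\sigma-1)v$ for all $v\in G^n$, and commutativity gives $(\sigma-1)^2v=0$. Since $p>2$, this fails for a basis vector moved by $\sigma$, so $\sigma=1$. Thus a homotopy equivalence of the unordered spaces lifts to the ordered ones. In either case we obtain a homotopy equivalence $h\colon F_n(L)\to F_n(L')$.

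The universal covering $X_n$ of $F_n(L)$ is the complement, in the product $S^{\times n}$, of the submanifolds $\{x_j=gx_i\}$, where $i<j$ and $g\in G$. They are connected and of codimension $2k-1$, and their intersections have codimension at least $4k-2$. Since $H^{2k-2}(S^{\times n})=0$, duality gives an equivariant embedding
$$H^{2k-2}(X_n)\subset H^{2k-1}(S^{\times n},X_n)=\bigoplus_{i<j}\Z[G].$$
Here $G^n$ acts on the $(i,j)$-summand by translations, through $g_j-g_i$. The projection $\mathrm{pr}_{ij}\colon X_n\to X$ identifies $H^{2k-2}(X)$ with the augmentation ideal $V_{ij}$ of that summand. It follows that the kernel of the action of $G^n$ on $H^{2k-2}(X_n)$ is the diagonal. Hence $h_*$ maps the diagonal isomorphically onto the diagonal.

Let $Z_{ij}$ be the cyclic group of order $p$ formed by the characters of $G^n$ that factor through $g_j-g_i$. The non-trivial characters in $H^{2k-2}(X_n;\C)$ are the non-trivial elements of the groups $Z_{ij}$, each with multiplicity one. The eigenlines of those in $Z_{ij}$ span $V_{ij}\otimes\C$. The equivalence $h$ takes a generator of $Z'_{12}$ to one of these characters. That character has order $p$, so it generates some $Z_{ij}$. Since $V_{ij}$ is the intersection of $V_{ij}\otimes\C$ with $H^{2k-2}(X_n)$, we get $\tilde h^*(V'_{12})=V_{ij}$.

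The projection $\mathrm{pr}_{ij}\colon F_n(L)\to F_2(L)$ has a section $s$: put the remaining points close to $x_i$, along the flow of the nowhere vanishing vector field $z\mapsto\sqrt{-1}z$. On fundamental groups, $s$ maps the diagonal isomorphically onto the diagonal. Therefore $f=\mathrm{pr}_{12}\circ h\circ s$ has both properties.
\end{proof}

\subsection{A constraint on homotopy equivalences}

For a unit $q$, let $n_L(q)$ be the number of indices $i$ with $q_i=\pm q$.

\begin{thm}\label{constraint}
Assume $(\mathrm H)$ and $(\mathrm I_{2k-1})$, and suppose that $L'$ has no proper split. Then there are a unit $\alpha\in G$ and a scalar $\lambda\in\F^\times$ such that
$$n_{L'}(\alpha q)=\lambda\,n_L(q)\quad\text{in }\F$$
for every unit $q$.
\end{thm}

\begin{proof}
Take $f$ as in Lemma \ref{reduce}, and let $\Phi\colon V\to V$ be the automorphism induced by $\tilde f$. The map $f_*$ induces an endomorphism of the quotient $G$ of $G\times G$ by the diagonal. It is injective, because $\tilde f^*$ is an equivariant isomorphism and $G$ acts faithfully on $V_{\Z}$. So there is a unit $\alpha$ with
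\begin{equation}\label{equivariant}
\Phi\tau_g=\tau_{\alpha g}\Phi,\qquad\text{where }\tau_g[h]=[h+g].
\end{equation}

The map $\tilde f$ descends to a map $Y\to Y'$, which we also denote by $f$. It is an isomorphism on fundamental groups, so $f^*t'$ is a unit multiple of $t$. By (a) and (c), we have $f^*\bar a=\overline{\Phi a}+c_0(a)t^{k-1}$ for some $c_0\in V^*$. Apply $f^*$ to the formula (\ref{product}) for $L'$, and use $t^{2k-2}=0$ and (b). We obtain $\lambda_0\in\F^\times$ and $c\in V^*$ such that
\begin{equation}\label{natural}
\Phi\mu_{L'}(a,b)=\lambda_0\,\mu_L(\Phi a,\Phi b)+c(a)\Phi b+c(b)\Phi a
\end{equation}
for all $a,b\in V$.

By (\ref{natural}), if $\varphi$ is simple for $L$, then $\varphi\circ\Phi$ is simple for $L'$. Proposition \ref{simple} therefore gives $\delta_0\circ\Phi=\nu\delta_{g_0}$ for some $\nu\in\F^\times$ and $g_0\in G$. By (\ref{equivariant}) we have $\delta_{\alpha g}\circ\Phi=\nu\delta_{g_0+g}$ for all $g$. In other words, $\Phi$ is $\nu$ times the map induced by the permutation $g\mapsto\alpha(g-g_0)$.

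In particular, $\Phi$ preserves disjoint pairs. For such a pair $(a,b)$, evaluate the characteristic function of the support of $\Phi b$ on (\ref{natural}). By (\ref{recover}) we get $\nu\,\omega_{L'}(a,b)=\lambda_0\,\omega_L(\Phi a,\Phi b)$. Lemma \ref{omega} (1) turns this into
$$\sum_i(q'_i)^{-1}\omega_{q'_i}=\lambda\sum_i(\alpha q_i)^{-1}\omega_{\alpha q_i},\qquad\lambda=\lambda_0\nu\alpha\in\F^\times.$$
The function $q^{-1}\omega_q$ depends only on $\pm q$, and at most $2k$ such classes occur here. The theorem follows from Lemma \ref{indep}.
\end{proof}

\section{Application to three-dimensional lens spaces}
\label{sec:three}

\subsection{The classification}

\begin{thm}\label{main3}
Let $L$ and $L'$ be three-dimensional lens spaces, and let $n\ge2$. The following are equivalent.
\begin{enumerate}
\item $F_n(L)$ and $F_n(L')$ are homotopy equivalent.
\item $B_n(L)$ and $B_n(L')$ are homotopy equivalent.
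\item $L$ and $L'$ are homeomorphic.
\end{enumerate}
\end{thm}

We shall verify the hypotheses of Theorem \ref{constraint} for $k=2$. Here $p\geq5$ is arbitrary, and $\ell$ is any prime divisor of $p$.

\subsection{Two combinatorial lemmas}

\begin{lem}\label{I3}
The condition $(\mathrm I_3)$ holds.
\end{lem}

\begin{proof}
For $u$ prime to $p$ with $2\le u<p/2$, put $m(u)=\lfloor p/u\rfloor\ge2$ and $x_j(u)=\lceil jp/u\rceil$. By (\ref{chi}), $\chi_u$ is the characteristic function of $\{x_1(u),\dots,x_{u-1}(u)\}$. We have
$$x_1(u)=m(u)+1,\qquad x_{u-1}(u)\le p-2,\qquad x_u(u)=p,$$
and each difference $x_{j+1}(u)-x_j(u)$ is $m(u)$ or $m(u)+1$. In particular, the support of $\chi_u$ does not contain two consecutive integers.

It suffices to show that, for any non-empty set of at most three indices, some point lies in exactly one of the supports. Let $m$ be the least value of $m(u)$ on this set, and $E$ the subset where it is attained. If $|E|=1$, the point $m+1$ has the required property.

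Otherwise, let $j$ be the least index for which the numbers $x_j(u)$, $u\in E$, are not all equal. We have $j\le\min E$, since $x_u(u')<p=x_u(u)$ for $u<u'$. These numbers take exactly two values, $x$ and $x+1$. The smaller is $x=x_j(\max E)$, which is at most $p-2$. So both $x$ and $x+1$ lie in the union of the supports. There are at most three supports, and none contains both points. Hence one of the two points lies in exactly one support.
\end{proof}

\begin{lem}\label{split3}
A three-dimensional lens space with a proper split is homogeneous.
\end{lem}

\begin{proof}
By Lemma \ref{omega} (1), the existence of a proper split depends only on the class of $L$ under $\sim$. So we may assume $L=L(p;1,q)$ with $0<q<p$. Take $U$ and $d$ as in Lemma \ref{minimal}. By Lemma \ref{omega} (2), the function $\psi_{1,d}+q^{-1}\psi_{q,d}$ is constant on $U^c$. Therefore the two $\{0,1\}$-valued functions $\psi_{1,d}$ and $\psi_{q,d}$ have the same level sets on $U^c$. Replacing $q$ by $p-q$ changes $\psi_{q,d}$ into $1-\psi_{q,d}$. So we may assume that they agree on $U^c$, that is,
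\begin{equation}\label{arcs}
\{x\notin U\ ;\ \langle qx\rangle<\langle qd\rangle\}=\{1,\dots,d-1\}.
\end{equation}

If $U=\{0,d\}$, the left hand side has $\langle qd\rangle-1$ elements. If $U=dG$, then $\langle qd\rangle=jd$ for some $j\geq1$, and the left hand side has $j(d-1)$ elements, with $d\ge2$. In both cases we get $\langle qd\rangle=d$. For $d=1$ this says $q=1$.

Let $d\ge2$. By (\ref{arcs}) we have $q<d$, and $\langle qx\rangle\le d$ for $1\le x\le d$. Suppose $q\ge2$, and let $x$ be the least positive integer with $qx>d$. Then $x\le d$ and $qx\le d+q<p$, so $\langle qx\rangle>d$. This is a contradiction, and $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Clearly (3) implies (1) and (2). Assume (1) or (2), so that $(\mathrm H)$ holds. If both spaces are homogeneous, then $L\sim L'$. Otherwise we may assume that $L'$ is not homogeneous. By Lemmas \ref{I3} and \ref{split3}, Theorem \ref{constraint} applies. Since $q'_1\ne\pm q'_2$, we have $n_{L'}(q'_1)=n_{L'}(q'_2)=1$. Hence $n_L(\alpha^{-1}q'_1)$ and $n_L(\alpha^{-1}q'_2)$ are both non-zero. This means $L\sim L'$, so $L$ and $L'$ are isometric.
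\end{proof}

\section{Application to lens spaces of higher dimensions}
\label{sec:high}

In this section $p$ is a prime and $\ell=p$. We denote the Bernoulli numbers by $\mathsf B_m$.

\subsection{Lens spaces of prime order}

\begin{thm}\label{mainhigh}
Let $k\ge2$, and let $p>k$ be a prime that does not divide the numerator of $\mathsf B_m$ for any even $m$ with $2\le m\le\min(4k-2,\,p-3)$. Let $L$ and $L'$ be lens spaces of dimension $2k-1$ with fundamental group $\Z/p$. If $F_n(L)\simeq F_n(L')$ or $B_n(L)\simeq B_n(L')$ for some $n\ge2$, then $L\sim L'$. In particular, $L$ and $L'$ are isometric.
\end{thm}

For a fixed $k$, the hypothesis excludes only finitely many primes, and it holds for every regular prime $p>k$. In dimension five it holds for every prime $p\ge5$. We need one lemma for the proof.

\begin{lem}\label{Ihigh}
Under the hypothesis of Theorem \ref{mainhigh} on $p$, the condition $(\mathrm I_{2k-1})$ holds.
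\end{lem}

\begin{proof}
We use Voronoi's congruence (\cite{IR} Proposition 15.2.3). For a positive integer $u$ prime to $p$ and an even $m$ with $2\le m\le p-3$, it reads
$$(u^m-1)\mathsf B_m\equiv m\,u^{m-1}\sum_{x=1}^{p-1}x^{m-1}\Bigl\lfloor\frac{ux}p\Bigr\rfloor\pmod p.$$

Suppose $\sum_{i=1}^sw_i\chi_{u_i}=0$, where $s\le2k-1$ and the integers $2\le u_i<p/2$ are distinct. Note that $2s\le p-3$. Summing (\ref{chi}), we get $\sum_iw_i\lfloor u_ix/p\rfloor=0$ in $\F$ for $1\le x\le p-1$. Put $y_i=u_i^{-2}$ and $c_i=w_iu_i$. For $1\le j\le s$, Voronoi's congruence with $m=2j$ gives
$$\mathsf B_{2j}\sum_{i=1}^sc_i(1-y_i^j)=0.$$
By hypothesis $\mathsf B_{2j}\ne0$ in $\F$. Setting $y_0=1$ and $c_0=-(c_1+\dots+c_s)$, we obtain $\sum_{i=0}^sc_iy_i^j=0$ for $0\le j\le s$. The elements $y_0,\dots,y_s$ are distinct, so their Vandermonde matrix is invertible. Hence all the $w_i$ vanish.
\end{proof}

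\begin{proof}[Proof of Theorem \ref{mainhigh}]
As before, we may assume that $L'$ is not homogeneous. Suppose that $L'$ has a proper split. Since $p$ is prime, Lemma \ref{minimal} gives a split $\{0,d\}$. After multiplying the $q'_i$ by $d$ and changing signs, we may assume that $\{0,1\}$ is a split and that $1\le q'_i<p/2$. By Lemma \ref{omega} (2), the function
$$\sum_{2\le u<p/2}n_{L'}(u)\,u^{-1}\chi_u$$
is constant, and it vanishes at $2$. At most $k$ of its coefficients are non-zero, and $0\le n_{L'}(u)\le k<p$. So Lemma \ref{Ihigh} shows that $n_{L'}(u)=0$ for $2\le u<p/2$. Then $L'$ is homogeneous, which is a contradiction.

Thus Theorem \ref{constraint} applies, and $n_{L'}(\alpha q)=\lambda n_L(q)$ in $\F$ for all units $q$. Summing over the classes $\pm q$ gives $k=\lambda k$, so $\lambda=1$. All the multiplicities are less than $p$, so they agree as integers. This proves $L\sim L'$.
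\end{proof}

\subsection{New examples of non-invariance}

\begin{cor}\label{examples}
In every odd dimension at least three, there are homotopy equivalent closed orientable manifolds $M$ and $M'$ such that $F_n(M)\not\simeq F_n(M')$ and $B_n(M)\not\simeq B_n(M')$ for all $n\ge2$.
\end{cor}

\begin{proof}
Given $k\geq2$, choose a prime $p\ge7$ satisfying the hypothesis of Theorem \ref{mainhigh}, and set
$$M=L(p;1,1,1,\dots,1),\qquad M'=L(p;2,2^{-1},1,\dots,1),$$
each with $k$ parameters. Two lens spaces with $q_1\cdots q_k=q'_1\cdots q'_k$ in $\Z/p$ are homotopy equivalent (\cite{Co} \S29), so $M\simeq M'$. Since $4\ne\pm1$ in $\Z/p$, the space $M'$ is not homogeneous, and $M\not\sim M'$. Now apply Theorem \ref{mainhigh}.
\end{proof}

\end{document}
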